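\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\QQ}{\mathbb{Q}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\divi}{div}
\newcommand{\stacks}[1]{\cite[Tag #1]{Stacks}}

\begin{document}

\title{Finite Generation of Local Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The divisor class group of a rational singularity is known to be finitely generated in dimension two and over the complex numbers. We prove this in every dimension and characteristic, for all excellent normal local rings which are $S_3$ and have rational singularities in codimension two. This includes $F$-rational and strongly $F$-regular rings, and BCM-rational rings of mixed characteristic. On such rings every numerically $\QQ$-Cartier divisor is shown to be $\QQ$-Cartier.
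\end{abstract}

\maketitle

\section{Introduction}

The divisor class group of a normal local ring is expected to behave like the Picard group of a projective variety, with a continuous part and a finitely generated discrete part \cite[XIII, \S5]{SGA2}. For a rational singularity the continuous part should vanish. Lipman proved that a rational surface singularity has finite class group \cite{Lipman}, and Storch that a complex analytic rational singularity has finitely generated class group \cite{Storch}.

For rings containing a field, Boutot constructed a local Picard scheme and proved finiteness results for it assuming resolution of singularities \cite{Boutot}. In characteristic $p$, Carvajal-Rojas bounded the orders of torsion classes on a strongly $F$-regular local ring \cite{CR}, and Polstra showed that the torsion subgroup is finite \cite{Polstra}. There are related results on torsion in mixed characteristic \cite{CLMST}. As far as we know, finite generation of the whole group has remained open in higher dimension, even for strongly $F$-regular rings.

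We prove finite generation with no assumption on the characteristic or the residue field, and without resolution of singularities.

\begin{theorem}[Theorem \ref{main1} and Corollary \ref{cases}]
Let $R$ be an excellent normal local ring. Suppose that $R$ is $S_3$ and that $R_\p$ is a rational singularity for every prime $\p$ of height two. Then $\Cl(R)$ is finitely generated.

In particular the class group of an excellent normal local ring $R$ is finitely generated in each of the following cases:
\begin{enumerate}
\item $R$ is $F$-rational, for instance $F$-finite and strongly $F$-regular;
\item $\widehat{R}$ is pseudo-rational, for instance BCM-rational;
\item $R$ is an isolated singularity of depth at least three.
\end{enumerate}
\end{theorem}

The proof also extends two results known for varieties with rational singularities in characteristic zero, due respectively to Boucksom--de Fernex--Favre--Urbinati \cite{BdFFU} and Kawamata \cite[Lemma 1.1]{Kawamata}.

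\begin{theorem}[Corollary \ref{main2}]
Let $R$ be an excellent normal domain which is $S_3$ and has rational singularities in codimension two. Then every numerically $\QQ$-Cartier divisor on $\Spec R$ is $\QQ$-Cartier, and the group of Weil divisors modulo $\QQ$-Cartier ones is finitely generated. In particular the $\QQ$-factorial locus is open.
\end{theorem}

The argument is by counting. Gabber's local uniformisation reduces us to classes which come from numerically trivial line bundles on a fixed alteration. By Keeler's relative Fujita vanishing these are described by matrices of bounded size, so any sequence of them has a limit over a larger local ring $R^\sharp$. If there were infinitely many such classes then, comparing them on thickenings of the closed fibre, we would find uncountably many limits. On the other hand a finite index subgroup of $\Cl(R^\sharp)$ consists of rigid modules, and we show that a Noetherian local ring has only countably many of these.

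\section{Preliminaries}

If $A\to B$ is a flat local map of Noetherian local rings, then two finite $A$-modules which become isomorphic over $B$ are isomorphic \cite[IV, 2.5.8]{EGA}. In particular if both rings are normal then $\Cl(A)\to\Cl(B)$ is injective. We use this without further comment.

\begin{definition}
A two-dimensional normal local ring is a rational singularity if it has a desingularisation $Y$ with $H^1(Y,\OO_Y)=0$. An excellent ring $R$ satisfies $(\ast)$ if it is normal, $\operatorname{depth}R_\p\geq\min(3,\dim R_\p)$ for all primes $\p$, and $R_\p$ is a rational singularity whenever $\dim R_\p=2$.
\end{definition}

\begin{theorem}\cite[Proposition 17.1]{Lipman}\label{lipman}
A two-dimensional rational singularity has finite class group.
\end{theorem}

\begin{lemma}\label{ascent}
Let $A\to B$ be a regular map of excellent rings. If $A$ satisfies $(\ast)$ then so does $B$.
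\end{lemma}

\begin{proof}
Normality and $S_3$ ascend along flat maps with regular fibres. Let $\q\subset B$ have height two and lie over $\p$. If $\p$ has height at most one then $B_\q$ is regular. Otherwise $\p$ has height two. A desingularisation of $A_\p$ then pulls back to one of $B_\q$, and the vanishing of $H^1$ follows by flat base change.
\end{proof}

Let $R$ be an excellent normal domain and $X=\Spec R$. By an \emph{alteration} we mean a projective, surjective, generically finite morphism $T\to X$ with $T$ normal and integral. We write $S=H^0(T,\OO_T)$, and $\pi\colon\Spec S\to X$ for the induced finite map. The morphism $T\to\Spec S$ is an isomorphism outside a closed subset of codimension at least two in $\Spec S$. Pushing forward divisors gives a homomorphism
\[\rho\colon\Pic(T)\to\Cl(S).\]
Its kernel is finitely generated, since there are finitely many exceptional divisors. We write $\Pic^\tau(T)$ for the group of line bundles which are numerically trivial on the fibres of $T\to X$.

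\begin{definition}
For an alteration $T\to X$ put
\[\Cl_T(R)=\{c\in\Cl(R)\mid \pi^*c\in\rho(\Pic^\tau(T))\}.\]
A Weil divisor is numerically $\QQ$-Cartier if a non-zero multiple of its class lies in $\Cl_T(R)$ for some $T$.
\end{definition}

Usually one asks for $T\to X$ to be birational. Allowing alterations only makes our statements stronger.

\begin{theorem}\cite[Theorems 1.5 and 3.6]{Keeler}\label{keeler}
Let $T$ be projective over a Noetherian ring.
\begin{enumerate}
\item For $H$ ample and $\mathcal{F}$ coherent there is $m_0$ such that $H^i(T,\mathcal{F}\otimes H^m\otimes L)=0$ for all $i>0$, $m\geq m_0$ and all nef line bundles $L$.
\item The group $\Pic(T)/\Pic^\tau(T)$ is finitely generated.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{generation}
Let $(R,\m)$ be an excellent normal local ring and $T$ an alteration. There are an invertible ideal $H\subseteq\OO_T$ and an integer $r$ such that $H\otimes L$ is generated by $r$ global sections for every $L\in\Pic^\tau(T)$.
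\end{lemma}

\begin{proof}
Let $T_1$ be the closed fibre and $H$ a high power of a very ample line bundle. By Theorem \ref{keeler} and Castelnuovo--Mumford regularity, for every $L\in\Pic^\tau(T)$ the bundle $H\otimes L$ is globally generated and its restriction to $T_1$ has no higher cohomology. Euler characteristics are numerical invariants, so
\[h^0(T_1,H\otimes L)=\chi(T_1,H)=:r.\]
Choose $r$ global sections spanning the image of restriction to $T_1$. They generate along $T_1$, hence everywhere. Finally $H^{-1}$ has a non-zero section because $T\to X$ is generically finite, and this embeds $H$ in $\OO_T$.
\end{proof}

The next statement is Gabber's weak local uniformisation theorem, combined with the standard form of coverings for the alteration topology. We have applied Chow's lemma and normalised to make $T$ projective and normal.

\begin{theorem}\cite[VII, Th\'eor\`eme 1.1 and II, Th\'eor\`eme 3.2.1]{ILO}\label{gabber}
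Let $X$ be the spectrum of an excellent normal domain. There are an alteration $T\to X$, a finite cover of $T$ by non-empty open sets $W_j$, and $X$-morphisms $W_j\to V_j$, where each $V_j$ is regular, integral, and of finite type, dominant and generically finite over $X$.
\end{theorem}

Fix a non-principal ultrafilter $\UU$ on $\mathbb{N}$. A property holds for \emph{most} $i$ if it holds on a set belonging to $\UU$. We write $N^\UU$ for the ultrapower of $N$, that is the set of sequences in $N$ up to equality for most $i$. The following construction is the catapower of \cite{Schoutens}.

\begin{definition}
For a complete Noetherian local ring $(R,\m,k)$ and a finite $R$-module $N$ put
\[N^\sharp=\varprojlim_n\,(N/\m^nN)^\UU.\]
Any sequence $(x_i)$ in $N$ defines an element $x^\sharp\in N^\sharp$, which we call its limit.
\end{definition}

Limits commute with $R$-linear and $R$-bilinear maps of finite modules.

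\begin{lemma}\label{sharp}
The ring $R^\sharp$ is complete, Noetherian and local, and $R\to R^\sharp$ is regular. For a finite module $N$ we have $N^\sharp=N\otimes_RR^\sharp$ and $N^\sharp/\m^nN^\sharp=(N/\m^nN)^\UU$. If $S$ is a finite local $R$-algebra then $S^\sharp$ is local.
\end{lemma}

\begin{proof}
Ultrapowers are exact and commute with finite direct sums. Hence $(N/\m^nN)^\UU=N\otimes_R(R/\m^n)^\UU$, and $(R/\m^n)^\UU$ is flat over $R/\m^n$. Flatness of $R^\sharp$ and the two formulas follow from \stacks{0912}. So $R^\sharp$ is $\m$-adically complete and $R^\sharp/\m R^\sharp=k^\UU$ is a field, which makes $R^\sharp$ Noetherian and local.

For a finite field extension $k'/k$ the ring $k'\otimes_kk^\UU=(k')^\UU$ is a field. This proves the last claim and shows that $k^\UU/k$ is separable. The map $R\to R^\sharp$ is therefore regular by \stacks{07PM}.
\end{proof}

\begin{lemma}\label{count}
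Let $\Lambda$ be an infinite abelian group and $\Lambda_1\supseteq\Lambda_2\supseteq\cdots$ subgroups with trivial intersection. Call two sequences $(\lambda_i)$, $(\lambda_i')$ in $\Lambda$ asymptotic if, for each $n$, we have $\lambda_i-\lambda_i'\in\Lambda_n$ for most $i$. Then there are uncountably many pairwise non-asymptotic sequences.
\end{lemma}

\begin{proof}
If some $\Lambda/\Lambda_n$ is infinite then its ultrapower is uncountable, by a diagonal argument, and we are done. Otherwise $\varprojlim\Lambda/\Lambda_n$ is an infinite profinite group, so it is uncountable. Each of its elements is the limit of a sequence in $\Lambda$, and sequences converging to different elements are not asymptotic.
\end{proof}

\section{Rigid Modules}

A finite module $M$ is \emph{rigid} if $\Ext^1(M,M)=0$. In this section we show that there are only countably many such modules over a local ring, and deduce that class groups are countable under $(\ast)$.

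Over a finite dimensional algebra this follows from the openness of the orbit of a rigid module \cite{Gabriel}. That idea has been applied to semidualising modules in \cite{NSW} and to graded maximal Cohen--Macaulay modules in \cite{DS}. Over a general local ring a presentation has infinitely many coefficients, which may depend inseparably on one another, so a tangent space calculation is not enough. We instead deform over a perfect valuation ring.

Let $F=F_0\oplus F_1\oplus F_2$ be a graded finite free module. A \emph{differential} on $F$ is an endomorphism $\partial$ of degree $-1$ with $\partial^2=0$. We say it \emph{resolves} $M$ if there is an exact sequence $F_2\to F_1\to F_0\to M\to0$ whose first two maps are given by $\partial$. We write $\partial\sim\partial'$ if two differentials are conjugate by a graded automorphism. The first part of the next lemma is an adic approximation argument in the spirit of \cite{Eisenbud}.

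\begin{lemma}\label{determinacy}
Let $(A,\m)$ be a Noetherian local ring and let $\partial$ resolve a rigid module $M$. There is an integer $N$ with the following properties. Let $C$ be a flat, $\m$-adically complete $A$-algebra, not necessarily Noetherian, and $\partial'$ a differential on $F\otimes C$.
\begin{enumerate}
\item If $\partial'\equiv\partial$ modulo $\m^N$, then $\partial'\sim\partial$.
\item Let $\tau\in C$ be a non-zerodivisor such that $C$ is $\tau$-adically complete and $C/\tau$ is $A$-flat and $\m$-adically complete. If $\partial'\equiv\partial$ modulo $(\m^N,\tau)$, then $\partial'\sim\partial$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E^i$ be the module of endomorphisms of $F$ of degree $-i$ and consider the complex
\[E^0\xrightarrow{d^0}E^1\xrightarrow{d^1}E^2,\qquad d^0\gamma=\gamma\partial-\partial\gamma,\quad d^1\varepsilon=\partial\varepsilon+\varepsilon\partial.\]
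We claim it is exact. Write $\varphi\colon F_1\to F_0$ and $\psi\colon F_2\to F_1$ for the components of $\partial$, and let $\varepsilon=(\alpha,\beta)$ satisfy $\alpha\psi+\varphi\beta=0$. Then $\alpha$ induces a cocycle $F_1\to M$. As $M$ is rigid we can write $\alpha=\gamma_0\varphi-\varphi\gamma_1$. Now $\varphi(\beta-\gamma_1\psi)=0$, so $\beta=\gamma_1\psi-\psi\gamma_2$ for some $\gamma_2$, as required.

By Artin--Rees there is $c$ with
\[\im(d^i)\cap\m^nE^{i+1}\subseteq d^i(\m^{n-c}E^i)\]
for $n\geq c$ and $i=0,1$. These inclusions, and the exactness, persist after flat base change. Put $N=2c+1$.

For (1), suppose $\partial'=\partial+\varepsilon$ with $\varepsilon\equiv0$ modulo $\m^n$, where $n\geq N$. Then $d^1\varepsilon=-\varepsilon^2$, so $d^1\varepsilon=d^1\eta$ with $\eta\equiv0$ modulo $\m^{2n-c}$. Hence $\varepsilon-\eta=d^0\gamma$ with $\gamma\equiv0$ modulo $\m^{n-c}$, and
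\[(1+\gamma)^{-1}\partial'(1+\gamma)\equiv\partial\pmod{\m^{2n-2c}}.\]
Since $2n-2c>n$ we may iterate, and the product of the conjugating matrices converges.

For (2), apply (1) to $C/\tau$ and lift the conjugating matrix. We may then assume $\partial'=\partial+\tau^j\varepsilon$ with $j\geq1$. We have $d^1\varepsilon=-\tau^j\varepsilon^2$, so exactness over $C/\tau$ gives $\varepsilon\equiv d^0\gamma$ modulo $\tau$. Conjugating by $1+\tau^j\gamma$ increases $j$, and again the process converges.
\end{proof}

\begin{theorem}\label{rigid}
A Noetherian local ring $(A,\m,k)$ has only countably many isomorphism classes of rigid modules.
\end{theorem}

\begin{proof}
After a flat local extension \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA} we may assume that $A$ is complete and $k$ is algebraically closed. If $k$ has characteristic $p>0$, let $W(B)$ denote the Witt vectors of a perfect ring $B$. If $k$ has characteristic zero, put $W(B)=B$ and ignore the word perfect.

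\medskip\noindent\textbf{Step 1: Sort the modules into countably many types.}\medskip

Write $A=W(k)[[x_1,\dots,x_e]]/(f_1,\dots,f_s)$. There is a countable algebraically closed subfield $k_0\subseteq k$ such that the $f_j$ have coefficients in $W(k_0)$. Let $(A_0,\m_0)$ be the quotient of $W(k_0)[[x_1,\dots,x_e]]$ by the $f_j$. For a perfect $k_0$-algebra $B$ put
\[A_B=\varprojlim_n\,(A_0/\m_0^n)\otimes_{W(k_0)}W(B).\]
This is functorial in $B$, and $A_k=A$. By \stacks{0912}, any $k_0$-algebra map $k\to B$ makes $A_B$ a flat, $\m$-adically complete $A$-algebra. If $B$ is a field then $A_B$ is Noetherian and local. For each $N$ fix a decomposition of $A_0/\m_0^N$ into cyclic $W(k_0)$-modules. Taking Witt coordinates then identifies the set $A_B/\m_0^NA_B$ with a finite power of $B$, functorially in $B$.

For each rigid module choose a differential $\partial$ resolving it, written as a matrix, and an integer $N$ as in Lemma \ref{determinacy}. The reduction of $\partial$ modulo $\m^N$ is a point $\xi\in k^\ell$. The \emph{type} of $\partial$ consists of the ranks of the $F_i$, the integer $N$, and the ideal of polynomials over $k_0$ vanishing at $\xi$. There are countably many types, so it suffices to show that differentials of the same type resolve isomorphic modules.

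\medskip\noindent\textbf{Step 2: Move $\xi$ into general position.}\medskip

Let $V$ be the $t$-adic completion of $k[t^{1/p^\infty}]$, or $k[[t]]$ in characteristic zero. It is a perfect henselian valuation ring with residue field $k$. Choose a transcendence basis $y_1,\dots,y_d$ of $k_0(\xi)/k_0$ and extend it to one of $k/k_0$. Choose also $h_1,\dots,h_d\in tk[[t]]$ algebraically independent over $k$.

Send $y_j$ to $y_j+h_j$ and fix the remaining basis elements. This embeds a purely transcendental extension of $k_0$ in $V$. The embedding extends to the perfect closure, and then by Hensel's lemma to a $k_0$-algebra map $\iota\colon k\to V$ inducing the identity on the residue field. By construction $k(\iota\xi)$ has transcendence degree $d$ over $k$. As $k_0$ is algebraically closed, $k_0(\iota\xi)$ and $k$ are linearly disjoint over $k_0$.

View $C=A_V$ as an $A$-algebra through the inclusion $k\subset V$. We claim that $\iota\partial\sim\partial$ over $C$. The two differentials have the same image in $A_k$. A Witt vector of finite length with entries in the maximal ideal of $V$ is divisible by the Teichm\"uller element $\tau=[t^{1/p^a}]$ for $a\gg0$. Thus for large $a$ we have $\iota\partial\equiv\partial$ modulo $(\m^N,\tau)$. In characteristic zero take $\tau=t$.

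It remains to check the hypotheses on $\tau$. Each $C_n=(A/\m^n)\otimes_{W(k)}W(V)$ has a finite filtration with quotients $V$. So $\tau$ is a non-zerodivisor on $C_n$, and $C_n$ is $\tau$-adically complete. Passing to the limit, the same holds for $C$, and $C/\tau=\varprojlim C_n/\tau$. In positive characteristic $W(V)/\tau$ has no $p$-torsion, so in all cases it is flat over $W(k)$. Hence $C/\tau$ is $A$-flat and $\m$-adically complete by \stacks{0912}. The claim now follows from Lemma \ref{determinacy}(2).

\medskip\noindent\textbf{Step 3: Compare differentials of the same type.}\medskip

Let $\partial'$ have the same type as $\partial$, with point $\xi'$. There is an automorphism $\sigma$ of $k/k_0$ with $\sigma\xi=\xi'$. Lemma \ref{determinacy}(1) for $\partial'$ gives $\sigma\partial\sim\partial'$.

Let $\Omega$ be an algebraic closure of the fraction field of $V$. By linear disjointness $\sigma$ extends to an automorphism $\tilde\sigma$ of $\Omega$ fixing $\iota\xi$. Then $\tilde\sigma\iota\partial\equiv\iota\partial$ modulo $\m^N$. These two differentials are conjugate by Lemma \ref{determinacy}(1), applied to the flat map $A\to A_\Omega$ induced by $\iota$. Applying $\tilde\sigma$ to the conclusion of Step 2 gives $\tilde\sigma\iota\partial\sim\sigma\partial$. Altogether, over $A_\Omega$,
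\[\partial\sim\iota\partial\sim\tilde\sigma\iota\partial\sim\sigma\partial\sim\partial'.\]
The two modules are therefore isomorphic over $A_\Omega$, and so over $A$.
\end{proof}

\begin{corollary}\label{countable}
If a local ring $R$ satisfies $(\ast)$ then $\Cl(R)$ is countable.
\end{corollary}

\begin{proof}
The singular locus is closed of codimension at least two, so contains finitely many primes of height two. By Theorem \ref{lipman} the classes which are Cartier in codimension two form a subgroup of finite index. Let $M$ be a rank one reflexive module representing such a class. By Theorem \ref{rigid} it is enough to show that $M$ is rigid.

Let $U$ be the locus where $M$ is free and $Z$ its complement. Since $Z$ has codimension at least three and $R$ is $S_3$, we have $H^1(U,\OO_U)=H^2_Z(R)=0$. So any extension $0\to M\to M'\to M\to0$ splits over $U$. Both $M$ and $M'$ have depth at least two along $Z$, and hence the splitting extends to $\Spec R$.
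\end{proof}

\section{Class Groups}

We now pass from countability to finite generation. First we deal with the discrete part of the class group, for which no assumption on the singularities is needed.

\begin{lemma}\label{discrete}
Let $R$ be an excellent normal domain. There is an alteration $T$ such that $\Cl(R)/\Cl_T(R)$ is finitely generated.
\end{lemma}

\begin{proof}
Take $T$, $W_j$ and $V_j$ as in Theorem \ref{gabber}, and let $U\subseteq X$ be the regular locus. A Weil divisor $D$ on $X$ is Cartier on $U$. Pull it back to the preimage of $U$ and take the closure, to get divisors $D_T$ on $T$ and $D_j$ on $V_j$. These depend additively on $D$.

As $V_j$ is regular, $D_j$ is Cartier. Its pullback along the dominant map $W_j\to V_j$ differs from $D_T|_{W_j}$ by a Weil divisor $e_j(D)$ lying over $X\setminus U$. Such divisors form a finitely generated group. If every $e_j(D)$ vanishes then $D_T$ is Cartier.

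By Theorem \ref{keeler}(2), the divisors $D$ for which $D_T$ is Cartier and numerically trivial therefore form a subgroup with finitely generated quotient. For these $\rho(\OO_T(D_T))=\pi^*[D]$, so $[D]\in\Cl_T(R)$.
\end{proof}

It remains to show that $\Cl_T(R)$ is finite. We cannot simply work on $T$, since $S$ need not satisfy $(\ast)$ and $\Pic^\tau(T)$ may be very large. Taking norms is not enough either, as it loses the torsion. We need a way to record that a divisor comes from $R$ which survives passing to a limit.

Let $K\subseteq K'$ be the fraction fields of $R\subseteq S$. For a height one prime $\p$ of $R$ the module $S_\p$ is free over $R_\p$. Put
\[B=\bigcap_{\operatorname{ht}\p=1}S_\p\otimes_{R_\p}S_\p\subseteq K'\otimes_KK'.\]
This ring is the double dual of $S\otimes_RS$. It is therefore finite over $R$, and its formation commutes with flat base change. Multiplication gives a map $\mu\colon B\to S$. For $g\in K'^\times$ write $\delta(g)=g\otimes g^{-1}$.

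\begin{lemma}\label{descent}
For $\p$ of height one, $\delta(g)\in B_\p$ if and only if $g\in K^\times S_\p^\times$.
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformiser of $R_\p$. Write $g=\varpi^au$ and $g^{-1}=\varpi^bv$ with $u,v\in S_\p\setminus\varpi S_\p$. Then $u\otimes v$ is not divisible by $\varpi$, so $\delta(g)\in B_\p$ exactly when $a+b\geq0$. In that case $uv=\varpi^{-a-b}$ forces $a+b=0$, and $u$ is a unit. The converse is clear.
\end{proof}

\begin{theorem}\label{finite}
Let $(R,\m,k)$ be a complete normal local ring such that $\Cl(R^\sharp)$ is countable. Then $\Cl_T(R)$ is finite for every alteration $T$.
\end{theorem}

\begin{proof}
The ring $S$ is local because $R$ is complete. By Lemma \ref{sharp}, $R^\sharp\subseteq S^\sharp$ are normal local domains and $T^\sharp=T\times_X\Spec R^\sharp$ is an alteration with $H^0(T^\sharp,\OO_{T^\sharp})=S^\sharp$. The ring attached to $R^\sharp\subseteq S^\sharp$ as above is $B^\sharp$. We show that the kernel and image of $\pi^*\colon\Cl_T(R)\to\Cl(S)$ are both finite.

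We will twice use the following observation. Choose a $K$-basis of $K'$, scaled so that the coordinate functions on $K'\otimes_KK'$ map $B$ into $R$. A matrix $b=(b_{jl})$ with entries in $B$ has the form $b_{jl}=s_j\otimes t_l$, with $s_j,t_l\in K'$, exactly when it has rank at most one as an element of $K'^r\otimes_KK'^r$. This is the vanishing of $2\times2$ minors in the coordinates. So a limit of such matrices has the same form, with $s_j,t_l$ in the fraction field of $S^\sharp$.

\medskip\noindent\textbf{Step 1: The kernel of $\pi^*$ is finite.}\medskip

Let $Z=\delta(K'^\times)\cap B^\times$. By Lemma \ref{descent}, $\delta(g)\in Z$ exactly when $\divi(g)=\pi^*D$ for a Weil divisor $D$ on $X$. The kernel of $\delta$ is $K^\times$, so sending $\delta(g)$ to $[D]$ gives an isomorphism
\[\Lambda:=Z/\delta(S^\times)\simeq\ker(\Cl(R)\to\Cl(S)).\]
The same description holds over $R^\sharp$. Let $\Lambda_n$ be the image of $Z\cap(1+\m^nB)$.

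We check that $\bigcap\Lambda_n=0$. Suppose $\theta\in Z$ and that for every $n$ there is $u_n\in S^\times$ with $\theta\equiv\delta(u_n)$ modulo $\m^n$. The $R$-linear map
\[\lambda\colon S\to B,\qquad\lambda(u)=\theta\cdot(1\otimes u)-u\otimes1\]
has $\lambda(u_n)\in\m^nB$. By Artin--Rees, for large $n$ we have $\lambda(u_n)=\lambda(v)$ with $v\in\m S$. Then $u_n-v$ is a unit and $\theta=\delta(u_n-v)$.

Now $Z$ consists of the units of $B$ which are pure tensors and map to $1$ under $\mu$. These conditions pass to limits, so a sequence $(\theta_i)$ in $Z$ defines a class in $\Cl(R^\sharp)$. Suppose two sequences define the same class. Then $\theta^\sharp=\theta'^\sharp\delta(u)$ for a unit $u$ of $S^\sharp$. Reducing modulo $\m^n$, for most $i$ we have $\theta_i\equiv\theta_i'\delta(u_i)$ with $u_i\in S^\times$. So the two sequences are asymptotic in $\Lambda$. As $\Cl(R^\sharp)$ is countable, Lemma \ref{count} shows that $\Lambda$ is finite.

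\medskip\noindent\textbf{Step 2: Take limits of line bundles.}\medskip

From now on let
\[\Lambda=\{L\in\Pic^\tau(T)\mid\rho(L)\in\pi^*\Cl(R)\}.\]
Since $\pi^*\Cl_T(R)=\rho(\Lambda)$, it suffices to show that this group is finite.

Take $H\subseteq\OO_T$ and $r$ from Lemma \ref{generation}. Write each $L\in\Lambda$ as $\OO_T(\Delta)$, where $\Delta$ pushes forward to $\pi^*D$ for a Weil divisor $D$ on $X$. Choose global generators $s_1,\dots,s_r$ of $H(\Delta)$ and $t_1,\dots,t_r$ of $H(-\Delta)$. As elements of $K'$ they satisfy $s_j\in S(\pi^*D)$ and $t_l\in S(-\pi^*D)$. Since $D$ is principal at each height one prime,
\[b_{jl}=s_j\otimes t_l\in B,\qquad a_{jl}=\mu(b_{jl})=s_jt_l\in H^0(T,H^2).\]
The $a_{jl}$ generate $H^2$.

Let $(L_i)$ be a sequence in $\Lambda$, with matrices $b_i$ and $a_i$, and let $b^\sharp$ and $a^\sharp$ be their limits. The entries of $a^\sharp$ lie in $H^0(T^\sharp,H^2)$, and we claim they generate. It is enough to check this on the closed fibre. There the tuples of sections with a common zero form a closed subset of an affine space over $k$, cut out by finitely many polynomials. One of these is non-zero at $a_i$ for most $i$, and hence at $a^\sharp$.

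By the observation above we may write $b^\sharp_{jl}=\tilde s_j\otimes\tilde t_l$, and then $a^\sharp_{jl}=\tilde s_j\tilde t_l$. Let $\mathcal{I}$ and $\mathcal{J}$ be the fractional ideal sheaves on $T^\sharp$ generated by the $\tilde s_j$ and the $\tilde t_l$. We have $\mathcal{I}\mathcal{J}=H^2$, so both are invertible. We call $\mathcal{I}$ the limit bundle of the sequence.

\medskip\noindent\textbf{Step 3: There are countably many limit bundles.}\medskip

Fix a non-zero $h\in R\cap H^0(T,H)$. Let $\q$ be a height one prime of $R^\sharp$ not containing $h$. Over the semilocal principal ideal domain $S^\sharp_\q$ the map $T^\sharp\to\Spec S^\sharp$ is an isomorphism and $H$ is the unit ideal. So there $\mathcal{I}=(g)$ and $\mathcal{J}=(g^{-1})$ for some $g$. Then $\delta(g)$ is a $B^\sharp_\q$-linear combination of the $b^\sharp_{jl}$, and lies in $B^\sharp_\q$.

By Lemma \ref{descent}, away from $V(h)$ the divisor of $\mathcal{I}$ on $\Spec S^\sharp$ is pulled back from $\Spec R^\sharp$. Thus $\rho(\mathcal{I})$ lies in the subgroup generated by $\pi^*\Cl(R^\sharp)$ and the finitely many components of $V(h)$. This subgroup is countable, and so is the kernel of $\rho$. Hence there are only countably many possibilities for the isomorphism class of $\mathcal{I}$.

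\medskip\noindent\textbf{Step 4: Compare on thickenings of the closed fibre.}\medskip

Let $T_n=T\times_X\Spec R/\m^n$, and let $\Lambda_n$ be the kernel of $\Lambda\to\Pic(T_n)$. Suppose $L$ lies in every $\Lambda_n$. By the theorem on formal functions, $H^0(T,L)$ and $H^0(T_n,L)$ have the same image in $H^0(T_1,L)$ for large $n$. So $L$ has a section with no zeros on $T_1$, and is trivial. Thus $\bigcap\Lambda_n=0$. By Lemma \ref{count} and Step 3, it remains to show that two sequences $(L_i)$, $(L_i')$ with isomorphic limit bundles are asymptotic.

For a matrix $a$ of sections of $H^2$, let $Q(a)$ be the cokernel of the map $\OO^{\oplus r}\to(H^2)^{\oplus r}$ sending the $j$th basis vector to $(a_{jl})_l$. Its formation commutes with arbitrary base change. For $a_i$ this map is a surjection onto $H\otimes L_i$ followed by the inclusion of a subbundle, and likewise for $a^\sharp$ and $\mathcal{I}$. So the cokernels are locally free, with
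\[\det Q(a_i)\simeq H^{2r-1}\otimes L_i^{-1},\qquad\det Q(a^\sharp)\simeq H^{2r}\otimes\mathcal{I}^{-1}.\]

Fix $n$ and put $A=R/\m^n$. Then $R^\sharp/\m^nR^\sharp=A^\UU$ is the filtered colimit of the product rings $A^I$ for $I\in\UU$. Since $H^0(T,H^2)$ is finitely presented, the $a_i$ for $i\in I$ define a single matrix $a_I$ on $T\times_X\Spec A^I$. It restricts to $a_i$ on the $i$th factor and to $a^\sharp$ over $A^\UU$. The same holds for the second sequence.

By the usual limit arguments for finitely presented sheaves \cite[IV, 8.5.2 and 8.5.5]{EGA}, there is $I\in\UU$ such that $Q(a_I)$ and $Q(a_I')$ are locally free with isomorphic determinants. Restricting to the factors gives $L_i|_{T_n}\simeq L_i'|_{T_n}$ for all $i\in I$. The sequences are therefore asymptotic, which completes the proof.
\end{proof}

\begin{theorem}\label{main1}
Let $R$ be a local ring satisfying $(\ast)$. Then $\Cl(R)$ is finitely generated, and $\Cl_T(R)$ is finite for every alteration $T$.
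\end{theorem}

\begin{proof}
The maps $R\to\widehat{R}\to\widehat{R}^\sharp$ are regular, so $\widehat{R}^\sharp$ satisfies $(\ast)$ by Lemma \ref{ascent}. Its class group is countable by Corollary \ref{countable}.

Given $T$, its base change to $\widehat{R}$ is normal, and any connected component $T'$ is an alteration of $\Spec\widehat{R}$. The injection $\Cl(R)\to\Cl(\widehat{R})$ sends $\Cl_T(R)$ into $\Cl_{T'}(\widehat{R})$, which is finite by Theorem \ref{finite}. Finite generation now follows from Lemma \ref{discrete}.
\end{proof}

\begin{remark}
Neither the depth condition nor the condition in codimension two can be dropped. Take a projectively normal abelian variety $Y$ over an algebraically closed field, and let $R$ be the local ring at the vertex of its cone. Then $\Cl(R)=\Pic(Y)/\mathbb{Z}\OO_Y(1)$ is not finitely generated if $\dim Y>0$. When $\dim Y=1$ the ring is Cohen--Macaulay, and when $\dim Y=2$ it is regular in codimension two.
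\end{remark}

\begin{corollary}\label{main2}
Let $R$ be a domain satisfying $(\ast)$ and $X=\Spec R$. Every numerically $\QQ$-Cartier divisor on $X$ is $\QQ$-Cartier. The group of Weil divisors modulo $\QQ$-Cartier ones is finitely generated, and the $\QQ$-factorial locus of $X$ is open.
\end{corollary}

\begin{proof}
Being numerically $\QQ$-Cartier is preserved by localisation. By Theorem \ref{main1} such a divisor is torsion in every $\Cl(R_\p)$, so it is $\QQ$-Cartier by quasi-compactness. The second claim then follows from Lemma \ref{discrete}. Finally $\Cl(R)\to\Cl(R_\p)$ is surjective. So $R_\p$ is $\QQ$-factorial exactly when each of finitely many fixed divisors is $\QQ$-Cartier at $\p$, which is an open condition.
\end{proof}

\begin{corollary}\label{cases}
Let $R$ be an excellent normal local ring. Then $\Cl(R)$ is finitely generated in each of the following cases:
\begin{enumerate}
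\item $R$ is $F$-rational, for instance $F$-finite and strongly $F$-regular;
\item $\widehat{R}$ is pseudo-rational, for instance BCM-rational;
\item $R$ is an isolated singularity of depth at least three.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{main1} it is enough that $R$ or $\widehat{R}$ satisfies $(\ast)$. This is clear in case (3).

A complete pseudo-rational ring is normal and Cohen--Macaulay. Its localisations are pseudo-rational, and in dimension two these are rational singularities \cite[\S\S2 and 4]{LT}. Complete BCM-rational rings are pseudo-rational by \cite[\S3]{MS}. This gives (2). In case (1) the completion is $F$-rational \cite{Velez}, hence pseudo-rational \cite{Smith}, and we are in case (2).
\end{proof}

\end{document}
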